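\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\on}{\operatorname}
\newcommand{\Hom}{\on{Hom}}\newcommand{\End}{\on{End}}
\newcommand{\tr}{\on{tr}}\newcommand{\ev}{\on{ev}}\newcommand{\coev}{\on{coev}}
\newcommand{\Rep}{\on{Rep}}\newcommand{\HC}{\on{HC}}
\newcommand{\g}{{\mathfrak g}}\newcommand{\h}{{\mathfrak h}}
\renewcommand{\l}{{\mathfrak l}}\renewcommand{\u}{{\mathfrak u}}
\newcommand{\s}{{\mathfrak s}}\newcommand{\m}{{\mathfrak m}}\newcommand{\n}{{\mathfrak n}}
\newcommand{\CC}{{\mathbb C}}\newcommand{\QQ}{{\mathbb Q}}\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\cC}{{\mathcal C}}\newcommand{\cM}{{\mathcal M}}
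\newcommand{\cZ}{{\mathcal Z}}\newcommand{\cF}{{\mathcal F}}
\newcommand{\one}{{\mathbf 1}}\newcommand{\tw}{{}^\tau}
\newcommand{\la}{\lambda}\newcommand{\al}{\alpha}\newcommand{\wh}{\widehat}

\begin{document}

\title{A twisted Kazhdan--Lusztig equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\sigma$ be an automorphism of finite order of a simple Lie algebra $\g$. The twisted Knizhnik--Zamolodchikov equation makes Harish-Chandra bimodules over $\g^\sigma$ into a braided module category over the Drinfeld category. We prove that at every irrational level this category is equivalent to the category of equivariant modules over the twisted reflection equation algebra of $U_q(\g)$ with a given central character, and that all central characters occur. We deduce the gauge equivalences of dynamical twists predicted by Enriquez and Etingof, flat quantizations of twisted conjugacy classes in all types, and a Kohno--Drinfeld theorem for quantum symmetric pairs, all at numerical values of $q$.
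\end{abstract}

\maketitle

\section*{Introduction}

In this paper, we identify the module categories defined by twisted Knizhnik--Zamolodchikov (KZ) equations with categories defined by quantum groups. In \cite{EE}, Enriquez and Etingof attached to an automorphism $\sigma$ of a quadratic Lie algebra $\g$ a dynamical pseudotwist $\Psi$ with base $\g^\sigma$, and used it to quantize the homogeneous spaces of De Concini. They expected their twists to agree with those built from $U_q(\g)$, through a twisted form of the Kazhdan--Lusztig equivalence (Remarks 3.7 and 4.8 of the arXiv version). We construct such an equivalence for simple $\g$. The deformation parameter is not formal: it is any complex number $\kappa\notin\QQ$.

Let $G$ be the simply connected group of $\g$, $T$ a maximal torus, and $\tau$ a diagram automorphism, possibly trivial. Let $S=T^\tau$, and let $\Lambda\subset\s^*$ be the character lattice of $S$. We set $q^a=e^{\pi i\kappa a}$, and $q^{2x}=\exp(2\pi i\kappa x)\in S$ for $x\in\s^*\simeq\s$. We denote by $\cC$ the braided category of finite dimensional $U_q(\g)$-modules. By the theorem of Kazhdan and Lusztig, it is also the category $\Rep G$ with the KZ associator. The two sides of our equivalence are the following.

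\medskip

(a) {\it The KZ side.} Let $\sigma\in\tau S$ have finite order, and let $L=G^\sigma$, with Lie algebra $\l$. Call $x\in\s^*$ {\it admissible} if $\kappa^{-1}$ is not in the $\QQ$-span of $1$ and the numbers $(x,\nu)$, $\nu\in\Lambda$. For instance, all rational $x$ are admissible. Let $\m_x$ be the maximal ideal of the center of $U(\l)$ given by the infinitesimal character $x$. Let $\HC(L)_x$ be the category of finitely generated $U(\l)$-bimodules whose adjoint action integrates to $L$, and which are killed on the right by a power of $\m_x$. For admissible $x$, the pseudotwist $\Psi$ converges on these bimodules and makes $\HC(L)_x$ a $\cC$-module category. The monodromy of the KZ equation around the origin gives it a {\it $\tau$-braiding}, i.e., a solution of the twisted reflection equation (Definition \ref{def:braid}).

\medskip

(b) {\it The quantum side.} Let $\cZ$ be the $\tau$-twisted reflection equation algebra. It is an algebra in the ind-completion of $\cC$, which deforms the functions on the coset $G\tau$ and carries the universal solution of the twisted reflection equation. Its invariants are central and form the algebra $\CC[G\tau]^G$, so each $g\in\tau S$ defines a maximal ideal $\n_g$ of them. Let $\HC_q(G\tau)_g$ be the category of finitely presented equivariant right $\cZ$-modules killed by a power of $\n_g$.

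\begin{theorem}\label{thm:main}
Let $\sigma\in\tau S$ have finite order, let $x$ be admissible, and set $g=\sigma q^{2x}$. There is an equivalence of $\cC$-module categories
$$
\HC_q(G\tau)_g\simeq\HC(G^\sigma)_x.
$$
It takes $\cZ/\n_g^n\cZ$ to $U(\l)/\m_x^nU(\l)$ for all $n$, and the universal solution of the reflection equation to the KZ monodromy. Every maximal ideal of $\CC[G\tau]^G$ is $\n_g$ for some such $g$.
\end{theorem}

No regularity or integrality is required of $x$. If $x$ is regular and dominant, the bimodules killed by $\m_x$ itself form the category $\mathcal O$ of $\l$ with weights in $x-\rho_\l+\Lambda$, by \cite{BG}. So the theorem gives quantum group models of these categories, together with their KZ associators. If $\tau=1$, then $\cZ$ is the locally finite part of $U_q(\g)$, and the theorem describes quantum Harish-Chandra bimodules with any central character by classical ones for a centralizer.

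Since $\cZ$ acts on every $\tau$-braided module category, we obtain a general Kohno--Drinfeld theorem. For an object $X$ of a module category, let $\langle X\rangle$ be the full subcategory of direct summands of the objects $V\otimes X$, $V\in\cC$.

\begin{theorem}\label{thm:KD}
Let $X\neq0$ be an object of a $\tau$-braided module category, killed by $\n_g$, where $g=\sigma q^{2x}$ is as above. Then there are a proper two-sided ideal $I\supset\m_x$ of $U(\l)$ and a faithful module functor $\langle U(\l)/I\rangle\to\langle X\rangle$, which preserves the $\tau$-braidings and takes $U(\l)/I$ to $X$. If $\End(X)=\CC$ and $I$ has codimension one, this functor is an equivalence.
\end{theorem}

We give three applications.

\medskip

(a') {\it Dynamical twists.} On generic cosets of $\Lambda$, the pseudotwists of \cite{EE} with base $\s$ are gauge equivalent, through the Kazhdan--Lusztig equivalence, to the twists of Etingof--Varchenko \cite{EV} and Etingof--Schedler--Schiffmann \cite{ESS} (Corollary \ref{cor:twists}). These are the two predictions of \cite{EE}, with a numerical parameter in place of the formal one.

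\medskip

(b') {\it Homogeneous spaces.} For every $\sigma$ of finite order, the KZ quantization of $G/G^\sigma$ is an explicit simple quotient of $\cZ$ (Corollary \ref{cor:classes}). In particular this quotient is a flat quantization of the twisted conjugacy class of $\sigma$, in every Lie type and for every $q$ which is not a root of unity.

\medskip

(c') {\it Quantum symmetric pairs.} The braided module category of a Letzter coideal subalgebra is equivalent to that of the twisted KZ equation, and so are the associated representations of the braid groups of type $B$ (Theorem \ref{thm:QSP}). De Commer, Neshveyev, Tuset and Yamashita conjectured this equivalence for $0<q<1$ and proved it in rank one \cite{DNTY1}. For Hermitian pairs we need a nonresonance condition, and we do not discuss the $C^*$-structures which are also part of their conjecture.

\medskip

The closest earlier results known to us are the following. The case of finite dimensional modules and $\sigma=1$ is \cite{KL}; see \cite{EK} for category $\mathcal O$ with a formal parameter. The twisted KZ equation was related to braid groups of type $B$ in \cite{En}. For a formal parameter, Kohno--Drinfeld theorems were proved by Brochier \cite{Br} when $\g^\sigma$ is a Cartan subalgebra, and in \cite{DNTY2} for symmetric pairs. The deformation-theoretic arguments used there do not reach a given value of $q$. Quantum conjugacy classes of classical groups were constructed by Mudrov \cite{Mu}, and Hoshino \cite{Ho} classified module categories with the fusion rules of a Levi subgroup in type $A$. The description of braided module categories by the reflection equation algebra comes from \cite{BBJ}; see also \cite{DM,FRS}.

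Our proof compares two determinants. The KZ monodromy defines maps from the covariants of $\cZ$ to those of $U(\l)$. Both are free modules over the centers, of the same rank, and both carry trace forms. Hence the quantum discriminant is locally divisible by the classical one. Letting $\sigma$ vary, we find enough factors to exhaust its degree, which forces all the comparison maps to be isomorphisms. Determinants of this kind go back to \cite{PRV} and, for $U_q(\g)$, to \cite{JL}.

\section{The twisted reflection equation algebra}

In this section, we fix conventions, construct $\cZ$, and let it act on braided module categories.

\medskip\noindent{\it Notation.} $P,P_+,Q,W,\rho$ have their usual meaning, short roots have square length $2$, and $x^2=(x,x)$. We identify $\s^*$ with $(\h^*)^\tau$, and $\Lambda=P/(1-\tau)P$ with the orthogonal projection of $P$, written $\mu\mapsto\bar\mu$. The weight spaces of $T$ and $S$ in $V$ are $V^{(\mu)}$ and $V[\nu]$. The simple module of highest weight $\la$ is $V_\la$, with highest weight vector $v_\la$ and dual covector $v_\la^*$.

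Let $\tw V$ be $V$ with the action twisted by $\tau^{-1}$, so that each element of $G\tau$ defines a linear map $V\to\tw V$. We identify $\tw V_\la$ with $V_{\tau\la}$ by matching highest weight vectors.

\subsection{Twisted conjugacy classes}\label{sect:classes}

We use the following facts from \cite{St,Sp}. Every semisimple conjugacy class in $G\tau$ meets $\tau S$. For $g\in\tau S$, the centralizer $G^g$ is connected and reductive, with maximal torus $S$. The characters $\chi_\la(g)=\tr(g|V_\la)$, $\la\in P_+^\tau$, form a basis of $\CC[G\tau]^G$. This algebra separates semisimple classes, and $\CC[\tau S]$ is finite over it.

Let $\Sigma$ be the finite set of pairs $(\al,\epsilon)$ such that $0\ne\al\in\Lambda$ and $\epsilon^{-1}$ is an eigenvalue of $\tau$ on $\g[\al]$. The roots of $G^{\tau s}$ are the $\al$ with $(\al,\al(s))\in\Sigma$.

We also use Luna's slice theorem \cite{Lu}. If $g\in\tau S$ and $H=G^g$, then $y\mapsto g\exp(y)$ identifies the completion of $\CC[G\tau]^G$ at $g$ with that of $\CC[\on{Lie}H]^H$ at $0$. It identifies the corresponding completions of $\Hom_G(V,\CC[G\tau])$ and $\Hom_H(V,\CC[\on{Lie}H])$, compatibly with products.

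\subsection{The category $\cC$}

We take $\Delta E_i=E_i\otimes1+K_i\otimes E_i$ and $\Delta F_i=F_i\otimes K_i^{-1}+1\otimes F_i$, and we consider modules of type $1$. The braiding $c$ satisfies
\begin{equation}\label{eq:c}
c(v\otimes v_\la)=q^{(\mu,\la)}v_\la\otimes v\qquad(v\in V^{(\mu)}).
\end{equation}
The ribbon twist $\vartheta$ acts on $V_\la$ by $\vartheta_\la=q^{(\la+\rho)^2-\rho^2}$, and $\dim_qV=\tr(q^{2\rho}|V)$. We denote the duality maps by $\ev:V^*\otimes V\to\one$, $\coev:\one\to V\otimes V^*$, $\ev':V\otimes V^*\to\one$ and $\coev':\one\to V^*\otimes V$.

Let $t\in S^2(\g)$ be inverse to the invariant form. The Drinfeld category is $\Rep G$ with the KZ associator and the braiding $(12)\circ q^t$. For $\kappa\notin\QQ$ there is a ribbon equivalence $\mathcal E$ from it to the category of $U_q(\g)$-modules, with $\mathcal E(V_\la)\simeq V_\la$ (\cite{KL,NT1}).

\begin{lemma}
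There is a tensor isomorphism $\mathcal E(\tw V)\simeq\tw\mathcal E(V)$ which respects the identifications $\tw V_\la=V_\la$, $\la\in P_+^\tau$.
\end{lemma}

{\em Proof.} By \cite{NT2}, a braided autoequivalence fixing all simple objects is isomorphic to the identity. So some tensor isomorphism exists. A symmetric $2$-cocycle on $P_+$ is trivial, so we can choose isomorphisms $\mathcal E(V_\la)\simeq V_\la$ compatible with the embeddings $V_{\la+\mu}\to V_\la\otimes V_\mu$. The two identifications $\tw V_\la=V_{\tau\la}$ then differ by $u(\la)$, for a character $u$ of $P$.

The lines $\Hom(V_{2\rho-\al_i},V_\rho\otimes V_\rho)$ are permuted by $\tau$. In both categories, a power of $\tau$ fixing $i$ acts trivially on the $i$-th line. Hence $u$ is trivial on the sum of each orbit of simple roots, i.e., on $Q^\tau$. Multiplying the tensor isomorphism by a central element of $G$, we make $u$ trivial on $P^\tau$.\hfill\qed\medskip

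We now identify the two categories, and suppress associativity constraints when possible. Since $\tau$ permutes canonical bases, the numbers $\tr(\tau|V_\la[\nu])$ are the same in both realizations.

\subsection{Braided module categories}

Module categories are assumed to be $\CC$-linear, additive and idempotent complete.

\begin{definition}\label{def:braid}
A {\it $\tau$-braiding} on a left $\cC$-module category is a family of isomorphisms $e_{V,X}:V\otimes X\to\tw V\otimes X$, natural in $V$ and $X$, such that
\begin{align}
e_{V,V'\otimes X}&=(c_{V',\tw V}\otimes1)(1\otimes e_{V,X})(c_{V,V'}\otimes1),\label{eq:B1}\\
e_{V\otimes V',X}&=(1\otimes e_{V',X})\,e_{V,V'\otimes X}.\label{eq:B2}
\end{align}
\end{definition}

If $V\simeq\tw V$, then $c$ and $e$ define a representation of the braid group of type $B_n$ on $V^{\otimes n}\otimes X$. For $f\in\End(V\otimes X)$, set $\tr_V(f)=(\ev\otimes1)(1\otimes f)(\coev'\otimes1)\in\End(X)$.

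\begin{lemma}\label{lem:tr}
1) $\tr_{\tw V}(e_{V,X}fe_{V,X}^{-1})=\tr_V(f)$.

2) If $\la\in P_+^\tau$, then $\vartheta_\la^{-1}\tr_{V_\la}(e_{V_\la,X})=\vartheta_\la\tr_{V_\la^*}(e^{-1}_{V_\la^*,X})$.
\end{lemma}

{\em Proof.} Since $e_{\one,X}=1$, the operator $e_{V^*\otimes V,X}$ preserves $\ev$ and $\coev'$. By (\ref{eq:B2}) and naturality, it conjugates $1\otimes f$ into $1\otimes efe^{-1}$. This gives 1).

By (\ref{eq:B1}) and (\ref{eq:B2}), the invariance of $\coev'$ reads
$$
c_{V,\tw V^*}(1\otimes e_{V^*,X})c_{V^*,V}\coev'=(1\otimes e_{V,X}^{-1})\coev'.
$$
Take $V=V_\la^*$ and compose with $\ev$. As $\ev\circ c_{V,V^*}=\vartheta_\la^{-1}\ev'$ and $c_{V^*,V}\circ\coev'=\vartheta_\la^{-1}\coev$, we get 2).\hfill\qed

\subsection{The algebra $\cZ$}

Let $\cZ=\bigoplus_{\la\in P_+}\tw V_\la^*\otimes V_\la$. It receives a natural map from $\tw M^*\otimes M$ for each $M\in\cC$. Its product is induced by
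$$
c_{\tw M^*\otimes M,\tw N^*}\otimes1:\ \tw M^*\otimes M\otimes\tw N^*\otimes N\to\tw(M\otimes N)^*\otimes M\otimes N.
$$
At $q=1$ this is $\CC[G\tau]$. Using $\ev'$, we identify
$$
\cZ(V):=\Hom(V,\cZ)=\bigoplus_\la\cZ(V)_\la,\qquad\cZ(V)_\la=\Hom(\tw V_\la\otimes V,V_\la).
$$
Any morphism $a:\tw M\otimes V\to M$ defines an element of $\cZ(V)$, the sum of its diagonal blocks. The product of $a$ with $b:\tw N\otimes V'\to N$ is the element of $\cZ(V\otimes V')$ defined by
\begin{equation}\label{eq:prod}
ab=(a\otimes b)(1\otimes c^{-1}_{V,\tw N}\otimes1).
\end{equation}

The algebra $\cZ(\one)$ has a basis $z_\la$, $\la\in P_+^\tau$, given by the identifications $\tw V_\la=V_\la$. By (\ref{eq:prod}), the map $z_\la\mapsto\chi_\la$ is an isomorphism onto $\CC[G\tau]^G$. Conjugating by the braiding of $M$ and $N$ shows that $\cZ(\one)$ is central.

\begin{lemma}\label{lem:action}
For every object $X$ of a $\tau$-braided module category, the maps
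$$
\mu_M=(\ev\otimes1)(1\otimes e_{M,X}\vartheta_M^{-1}):\ \tw M^*\otimes M\otimes X\to X
$$
define an action of $\cZ$, natural in $X$. The element $z_\la$ acts by $\vartheta_\la^{-1}\tr_{V_\la}(e_{V_\la,X})$.
\end{lemma}

{\em Proof.} In $\mu_M(1\otimes\mu_N)$, move $e_{M,X}$ past $\mu_N$ by naturality, and apply (\ref{eq:B1}) and (\ref{eq:B2}). The result is $\mu_{M\otimes N}$ composed with the crossings $c_{M,\tw N^*}$ and $c^{-1}_{\tw N^*,\tw M^*}$ and with the factor $\vartheta_{M\otimes N}(\vartheta_M\otimes\vartheta_N)^{-1}=c_{N,M}c_{M,N}$. Transposed to the dual factors, the latter changes $c^{-1}_{\tw N^*,\tw M^*}$ into $c_{\tw M^*,\tw N^*}$. This gives the product of $\cZ$. The other statements follow from the definition.\hfill\qed\medskip

Thus $X$ defines a module functor on free right $\cZ$-modules, $V\otimes\cZ\mapsto V\otimes X$. The operator $e_{V,X}$ is the image of a morphism $V\otimes\cZ\to\tw V\otimes\cZ$ independent of $X$. This is what we call the universal solution of the reflection equation.

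\section{The twisted KZ equation}

In this section, we evaluate the pseudotwist of \cite{EE} at numerical $\kappa$, and establish the properties of admissible points.

\subsection{The module category}\label{sect:KZ}

Let $\sigma\in\tau S$ have order $N$. Write $\g=\l\oplus\u$ with $\u=\on{Im}(\sigma-1)$, and $t=t_\l+t_\u$. Let $C\in U(\l)$ be the Casimir element of $t_\l$. Let $\ell\in\End(\u)$ be the operator with $e^{2\pi i\ell}=\sigma$ and eigenvalues in $(0,1)$. On $V\otimes V'\otimes X$, where $X$ is an $\l$-module, consider the equation
\begin{equation}\label{eq:KZ}
z\frac{dF}{dz}=\kappa\big(r(z)^{1,2}+A\big)F,\qquad r(z)=\frac{(z^\ell\otimes1)t_\u+zt_\l}{z-1},\quad A=t_\l^{2,3}+\tfrac12C^{(2)}.
\end{equation}
Let $F_0\sim z^{\kappa A}$ and $F_1\sim(1-z)^{\kappa t^{1,2}}$ be the solutions normalized at $0$ and $1$, and set
$$
\Psi=F_1^{-1}F_0:\ V\otimes(V'\otimes X)\to(V\otimes V')\otimes X.
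$$
For $\sigma=1$, this is the associator of the Drinfeld category. By \cite[Theorem 4.6]{EE}, $\Psi$ satisfies the pentagon axiom of a module category as a formal series in $\kappa$.

Suppose that $X$ is killed by a power of $\m_x$, with $x$ admissible. By Kostant's theorems \cite{Ko1,Ko2}, the algebra $(\End(V\otimes V')\otimes U(\l))^L$ is a finite free module over the center, and the infinitesimal characters of $V'\otimes X$ lie in $x+\Lambda$. So (\ref{eq:KZ}) is an equation in a finite dimensional algebra, and the eigenvalues of $A$ have the form $(x,\nu)+\frac12\nu^2$.

By admissibility, $\kappa\on{ad}A$ and $\kappa\on{ad}t^{1,2}$ have no nonzero rational eigenvalue. The method of Frobenius, in the variables $z^{1/N}$ and $1-z$, therefore defines $F_0$ and $F_1$. The operator $\Psi$ is holomorphic in the infinitesimal character near $x$. For fixed $X$, it is holomorphic in $\kappa$ off a discrete set which contains neither $0$ nor our value of $\kappa$. So the pentagon axiom holds by analytic continuation.

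\begin{proposition}\label{prop:KZ}
Finite direct sums of such modules $X$ form a $\tau$-braided module category, with
$$
e_{V,X}=(\sigma\otimes1)\,q^{C_{V\otimes X}-1\otimes C_X}.
$$
\end{proposition}

This is the structure studied in \cite{En,Br,DNTY1}; we recall the argument.

\medskip
{\em Proof.} Identity (\ref{eq:B2}) holds because $\Psi$ is $\l$-linear, natural in $X$, and commutes with $\sigma\otimes\sigma$.

Continuation around $0$, followed by $\sigma^{(2)}$, preserves (\ref{eq:KZ}) and multiplies $F_0$ on the right by $e_{V',X}$. We have $r(z)+r(1/z)^{2,1}=t_\l$. So the substitution $z\mapsto1/z$, followed by multiplication by a power of $z$ with exponent $\frac\kappa2(C_{V\otimes V'\otimes X}-C_X)$, exchanges $V$ and $V'$ in (\ref{eq:KZ}). Hence the twisted monodromy along a large circle is $e_{V',V\otimes X}$, and the solutions normalized at $1$ and $\infty$ are related by $\Psi^{2,1,3}$. The large circle is a half-turn around $1$, a turn around $0$, and a second half-turn around $1$. This is (\ref{eq:B1}).\hfill\qed\medskip

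We apply this to objects of $\HC(L)_x$ through their left action. By naturality, $\Psi$ and $e$ commute with the right action.

\subsection{Admissible points}

Let $W_\l$ be the Weyl group of $L$.

\begin{lemma}\label{lem:adm}
Every element of $\tau S$ has the form $g=\tau s=\sigma q^{2x}$, with $\sigma=\tau s_0$ of finite order and $x$ admissible. In this situation:

1) For $(\al,\epsilon)\in\Sigma$ and $j\in\ZZ$, we have $\al(s)=\epsilon q^{j\al^2}$ if and only if $\al(s_0)=\epsilon$ and $\langle x,\al^\vee\rangle=j$.

2) The map $\s^*/W_\l\to\on{Spec}\CC[G\tau]^G$, $y\mapsto\sigma q^{2y}$, is an isomorphism on the formal neighborhood of $x$.

3) If $\nu\in\Lambda$ and $\sigma q^{2(x+\nu)}$ is conjugate to $g$, then $x+\nu\in W_\l x$.
\end{lemma}

{\em Proof.} Write $\CC=\QQ\kappa^{-1}\oplus\mathbb F$, where $\mathbb F$ is a $\QQ$-subspace containing $1$. Decomposing a logarithm of $s$ accordingly gives $s_0$ and $x$.

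Now let $x$ be any admissible point, and let $\mathbb F_x$ be the $\QQ$-span of $1$ and $(x,\Lambda)$. For $a\in\mathbb F_x$, the number $q^a$ is a root of unity only if $a=0$. This proves 1).

Taking $j=0$ in 1), we see that the Weyl group of $G^g$ is the stabilizer of $x$ in $W_\l$. So 2) follows from the slice theorem.

In 3), the conjugating element takes $q^{2Nx}$ to $q^{2N(x+\nu)}$. Since $a\mapsto q^{2Na}$ is injective on $\mathbb F_x$, it takes $x$ to $x+\nu$. Therefore it commutes with $\sigma$ and lies in the connected group $L$.\hfill\qed

\section{The action of the center}

In this section, we compute the action of $\cZ(\one)$ on the KZ category. We do so for a class of module categories which also contains those defined by quantum dynamical twists.

\begin{definition}
A $\tau$-braided module category is {\it of Verma type} $(\sigma,x)$ if it is semisimple with simple objects $X_y$, $y\in x+\Lambda$, and there are isomorphisms
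$$
H_y^\nu(V):=\Hom(X_{y+\nu},V\otimes X_y)\simeq V[\nu],
$$
natural in $V$, under which $e$ acts by $\sigma q^{(y+\nu)^2-y^2}$. Either realization of $\cC$ may be used on the right side.
\end{definition}

Call $x$ {\it generic} if it is admissible and $(x,\nu)\notin\QQ$ for $0\ne\nu\in\Lambda$. For such $x$, the Verma modules over $\l$ with highest weights in $x-\rho_\l+\Lambda$, with the structure of Proposition \ref{prop:KZ}, form a category of Verma type $(\sigma,x)$.

\begin{lemma}\label{lem:D}
In a category of Verma type, there is a nowhere vanishing function $D$ on $x+\Lambda$ such that
$$
\tr_V(f)=\sum_\nu\frac{D(y+\nu)}{D(y)}\tr\big(f|H_y^\nu(V)\big)\qquad(f\in\End(V\otimes X_y)).
$$
It has the form $D(y)=\sum_\beta c_\beta q^{2(\beta,y)}$, where $\beta$ runs over $W\rho\cap\s^*$.
\end{lemma}

{\em Proof.} There are unique operators $\gamma$ on the spaces $H_y^\nu(V)$ such that $\tr_V(f)=\sum_\nu\tr(\gamma f|H_y^\nu(V))$. They are natural in $V$, by cyclicity of the partial trace for morphisms of $\cC$. They respect the composition maps
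$$
H_{y+\nu'}^\nu(V)\otimes H_y^{\nu'}(V')\to H_y^{\nu+\nu'}(V\otimes V'),
$$
since $\tr_{V\otimes V'}=\tr_{V'}\tr_V$. They commute with $e$ by Lemma \ref{lem:tr}. We show that they are scalars.

As $\rho\in\s^*$, the spaces $l_\la=H^{\bar\la}_y(V_\la)$ and $l_\la^*=H_y^{-\bar\la}(V_\la^*)$ are lines. (We omit $y$ from the notation.) The composite $l_\la l_\mu$ is the image of $l_{\la+\mu}$ under the embedding of the highest component, and similarly for $l^*$. The evaluation pairs $l_\la$ and $l_\la^*$ nondegenerately.

We use these lines as in the construction of \cite{KL,NT1}. Let $\xi_\mu\in V_\mu^*$ be a lowest weight vector, let $\mu$ be sufficiently dominant, and let $\eta,\eta'\in P$. Evaluation on extremal vectors gives
$$
\Hom(V_{\mu+\eta}\otimes V_\mu^*,V)=V^{(\eta)},\qquad\Hom(V_\mu\otimes V\otimes V_{\mu+\eta'}^*,\one)=(V^{(\eta')})^*.
$$
Let $\varphi$ and $\psi$ be elements of these spaces. Applying $\varphi$ to $l_{\mu+\eta}l_\mu^*$ gives a linear map $V^{(\eta)}\to H_y^{\bar\eta}(V)$. Compose the result with $l_\mu$ on the left and $l^*_{\mu+\eta'}$ on the right, and apply $\psi$. This amounts to applying to $l_{2\mu+\eta}l^*_{2\mu+\eta'}$ the restriction of $\psi(1\otimes\varphi\otimes1)$ to $V_{2\mu+\eta}\otimes V^*_{2\mu+\eta'}$. That restriction vanishes if $\eta\neq\eta'$. If $\eta=\eta'$, it is $\langle\psi,\varphi\rangle$ times a fixed nonzero multiple of the evaluation. Hence $\bigoplus_{\bar\eta=\nu}V^{(\eta)}\to H_y^\nu(V)$ is injective, and so bijective.

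Thus $H_y^\nu(V)$ is spanned by images of the lines $l_\la l_\mu^*$, with $\mu$ fixed and $\bar\la=\bar\mu+\nu$. The operator $e$ identifies $l_\la$ with $l_{\tau\la}$, so $\gamma$ acts on both by the same scalar. Writing $\la$ as a sum of fundamental weights, we see that its scalar on $l_\la$ depends only on $\bar\la$ and the base point. So $\gamma$ is a scalar $d(y,\nu)$ on $H_y^\nu(V)$. It does not depend on $V$, as we see by taking direct sums. Multiplicativity gives $d(y,\nu)=D(y+\nu)/D(y)$.

Taking $f=1$, we get $\sum_\nu\dim V[\nu]\,D(y+\nu)=\dim_qV\cdot D(y)$. So $\mu\mapsto D(x+\bar\mu)$ is an eigenfunction of $\CC[P]^W$ on $P$, with eigenvalue given by the regular element $q^{2\rho}$. It is therefore a combination of the characters $q^{2(w\rho,\mu)}$. Since it is invariant under $(1-\tau)P$, only those with $w\rho\in\s^*$ occur.\hfill\qed

\begin{proposition}\label{prop:center}
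In a category of Verma type $(\sigma,x)$, the element $z_\la$ acts on $X_y$ by $\chi_\la(\sigma q^{2y})$.
\end{proposition}

{\em Proof.} Set $m_\nu=\tr(\sigma|V_\la[\nu])=\tr(\sigma^{-1}|V_\la^*[-\nu])$ and $n_\mu=\sum_{\beta+\nu=\mu}c_\beta m_\nu$. Let $z_\la(y)$ be the scalar in question. We compute both sides of Lemma \ref{lem:tr}, 2) by Lemma \ref{lem:D}. Since $\beta^2=\rho^2$, we obtain
$$
D(y)z_\la(y)=\sum_\mu n_\mu\,q^{\mu^2-(\la+\rho)^2}q^{2(\mu,y)}=\sum_\mu n_\mu\,q^{(\la+\rho)^2-\mu^2}q^{2(\mu,y)}.
$$
The functions $q^{2(\mu,y)}$ are linearly independent on $x+\Lambda$, and $q$ is not a root of unity. So $n_\mu=0$ unless $\mu^2=(\la+\rho)^2$. Therefore
$$
D(y)z_\la(y)=\sum_\mu n_\mu q^{2(\mu,y)}=D(y)\chi_\la(\sigma q^{2y}).
$$
This proves the proposition.\hfill\qed\medskip

Let $x$ be admissible, and let $\wh Z$ be the $\m_x$-adic completion of the center $Z=\CC[\s^*]^{W_\l}$ of $U(\l)$. The action of $\cZ(\one)$ on the bimodules $U(\l)/\m_x^nU(\l)$ defines a homomorphism $\phi:\cZ(\one)\to\wh Z$.

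\begin{corollary}\label{cor:center}
$\phi(z_\la)$ is the expansion at $x$ of the function $y\mapsto\chi_\la(\sigma q^{2y})$. Hence $\phi$ identifies $\wh Z$ with the $\n_g$-adic completion of $\cZ(\one)$, where $g=\sigma q^{2x}$.
\end{corollary}

{\em Proof.} The partial trace defining $\phi(z_\la)$ is expressed through $\Psi^{\pm1}$ and $e$. So it is the expansion of a function of the infinitesimal character which is holomorphic near $x$. Generic points are dense, and at them Proposition \ref{prop:center} applies. The last statement is Lemma \ref{lem:adm}, 2).\hfill\qed

\section{Discriminants}

In this section, we introduce the discriminants of $\cZ$ and $U(\l)$. We compute the degree of the first one and find factors of the second one.

\subsection{The quantum discriminant}

For $a\in\cZ(V)$ and $b\in\cZ(V^*)$, set
$$
(a,b)=ab\circ\coev\in\cZ(\one).
$$
This is the composition pairing between $\Hom_\cZ(V\otimes\cZ,\cZ)$ and $\Hom_\cZ(\cZ,V\otimes\cZ)$. The following proposition also holds for $\kappa=0$, i.e., for $\cZ=\CC[G\tau]$. For $\tau=1$, its first part is the separation of variables of \cite{JL}; the use of canonical bases to prove it is due to Baumann \cite{Ba}.

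\begin{proposition}\label{prop:free}
1) $\cZ(V)$ is a free $\cZ(\one)$-module of rank $\dim V[0]$.

2) The determinant $\delta_V$ of the pairing is a nonzero multiple of $z_{\la(V)}$ plus a combination of the $z_\mu$ with $\mu<\la(V)$, for a weight $\la(V)\in P_+^\tau$ independent of $\kappa$.
\end{proposition}

{\em Proof.} For $a\in\cZ(V)_\la$, define a functional on $V^{(\la-\tau\la)}$ by $\langle a\rangle(v)=v_\la^*(a(v_{\tau\la}\otimes v))$. Write $\tau\la=\sum m_i\omega_i$. The presentation of $V_{\tau\la}$ as a module over the $F_i$ shows that $a\mapsto\langle a\rangle$ is an isomorphism onto the functionals which vanish on $\sum_iF_i^{m_i+1}V$.

The product of $a\in\cZ(V)_\la$ and $b\in\cZ(V')_\mu$ has components of degree $\le\la+\mu$ for the dominance order. By (\ref{eq:c}) and (\ref{eq:prod}), its top component satisfies
\begin{equation}\label{eq:top}
\langle(ab)_{\la+\mu}\rangle=q^{-(\tau\mu,\la-\tau\la)}\langle a\rangle\otimes\langle b\rangle.
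\end{equation}

Let $\mathbf B$ be the canonical basis of $V$. There are integers $n_i(b)\ge0$, independent of $q$, such that $F_i^nV$ is spanned by the $b\in\mathbf B$ with $n_i(b)\ge n$ (see \cite{Ka}). So $\cZ(V)_\la$ has a basis of dual vectors $b^*$, indexed by the $b$ of weight $\la-\tau\la$ with $n_i(b)\le m_i$ for all $i$.

Fix $b$ with weight in $(1-\tau)P$; there are $\dim V[0]$ such elements. The solutions $\la$ of the weight condition form a coset of $P^\tau$. The inequalities bound from below each coordinate of $\la$ in the basis of $P^\tau$ formed by orbit sums of fundamental weights, and they imply that $\la$ is dominant. So the set of $\la$ for which $b$ occurs has the form $\la_b+P_+^\tau$.

Let $a_b\in\cZ(V)_{\la_b}$ be the element with $\langle a_b\rangle=b^*$. By (\ref{eq:top}), the top components of the products $z_\mu a_b$ form a basis of $\cZ(V)$. Hence the $a_b$ are free generators.

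Let $a_{b'}$ be the similar generators of $\cZ(V^*)$. The element $(a_b,a_{b'})$ involves only those $z_\mu$ with $\mu\le\la_b+\la_{b'}$. By (\ref{eq:top}), its coefficient in degree $\la_b+\la_{b'}$ is
$$
q^{(\tau\la_{b'},\,\la_{b'}-\tau\la_{b'})}(b^*\otimes b^{\prime*})(\coev).
$$
These numbers form an invertible matrix, because the power of $q$ depends only on $b'$. Expanding the determinant, we get 2) with $\la(V)=\sum_b\la_b+\sum_{b'}\la_{b'}$.\hfill\qed\medskip

We view $\delta_V$ as a Laurent polynomial in $s\in S$, by evaluating it at $\tau s$. We will compare it with
$$
\Pi_V(s)=\prod_{(\al,\epsilon)\in\Sigma}\ \prod_{j\ge1}\big(\al(s)-\epsilon q^{j\al^2}\big)^{\dim V[j\al]}.
$$
Choose a real linear form $h$ on $\Lambda$ which is injective and positive on the projections of the simple roots. The {\it width} of a nonzero Laurent polynomial is the difference between the largest and the smallest value of $h$ on its support. Width is additive under products, and vanishes only on units.

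\begin{lemma}\label{lem:width}
$\delta_V$ and $\Pi_V$ have the same width.
\end{lemma}

{\em Proof.} By Proposition \ref{prop:free}, the width of $\delta_V$ is $h(\la(V)-w_0\la(V))$. So neither width depends on $\kappa$, and we may take $\kappa=0$. We show that $\delta_V$ and $\Pi_V$ then have the same divisor.

Outside a subset of codimension two in $S$, the group $H=G^{\tau s}$ has semisimple rank at most one. By the slice theorem, near such a point $\delta_V$ is a unit times the determinant of the pairing between $\Hom_H(V,\CC[\on{Lie}H])$ and $\Hom_H(V^*,\CC[\on{Lie}H])$.

If $H=S$, this determinant is a unit, as is $\Pi_V$. Suppose that $H$ has roots $\pm\al$. An irreducible summand of $V$ contributes only if its weights are $-k\al,\ldots,k\al$ for some $k\ge0$. Its covariants are then generated by harmonic polynomials of degree $k$, and it contributes $\al^{2k}$ up to a constant. The total order of vanishing is $2\sum_{j\ge1}\dim V[j\al]$, which is that of $\Pi_V$.\hfill\qed

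\subsection{The classical discriminant}

Write $U=U(\l)$. The spaces of bimodule maps $\Hom(V\otimes U,U)=\Hom_L(V,U)$ and $\Hom(U,V\otimes U)=(V\otimes U)^L$ are free $Z$-modules of rank $\dim V[0]$, by \cite{Ko1}. Let $\delta_V^\l\in Z$ be the determinant of their composition pairing. The following is the elementary half of the argument of \cite{PRV}.

\begin{lemma}\label{lem:PRV}
As a polynomial on $\s^*$, $\delta_V^\l$ is divisible by
$$
p_V(y)=\prod_\al\prod_{j\ge1}\big(\langle y,\al^\vee\rangle-j\big)^{\dim V[j\al]},
$$
where $\al$ runs over all roots of $L$.
\end{lemma}

{\em Proof.} By $W_\l$-invariance, it suffices to consider a simple root $\al$ of $L$. Let $\langle y,\al^\vee\rangle=j$, and let $Y$ be the simple $\l$-module generated by a highest weight vector $v_0$ of weight $y-\rho_\l$. The pairing at $y$ factors through $\Hom_\l(V\otimes Y,Y)$.

A map $a$ in this space is determined by the functional $v\mapsto v_0^*(a(v\otimes v_0))$ on $V[0]$. As $f_\al^jv_0=0$, this functional vanishes on $f_\al^jV[j\al]$, which has dimension $\dim V[j\al]$. So the pairing has corank at least $\dim V[j\al]$ at every point of the hyperplane $\langle y,\al^\vee\rangle=j$.\hfill\qed

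\section{Proof of the equivalence}

In this section, we prove Theorems \ref{thm:main} and \ref{thm:KD}, together with a product formula for $\delta_V$.

Fix $\sigma$ of finite order and $x$ admissible. Set $g=\sigma q^{2x}$ and $U_n=U/\m_x^nU$. By Lemma \ref{lem:action} and naturality, $\cZ$ acts on each $U_n$ by bimodule maps. Passing to the limit in $n$, we get $\wh Z$-linear maps
\begin{align*}
\phi_V&:\Hom_\cZ(V\otimes\cZ,\cZ)\otimes_{\cZ(\one)}\wh Z\to\Hom(V\otimes U,U)\otimes_Z\wh Z,\\
\phi'_V&:\Hom_\cZ(\cZ,V\otimes\cZ)\otimes_{\cZ(\one)}\wh Z\to\Hom(U,V\otimes U)\otimes_Z\wh Z.
\end{align*}
All four modules are free of rank $\dim V[0]$. These maps come from functors, so they preserve composition. Therefore
\begin{equation}\label{eq:det}
\phi(\delta_V)=\det\phi_V\cdot\det\phi'_V\cdot\delta_V^\l.
\end{equation}

\begin{theorem}\label{thm:det}
$\delta_V$ equals $\Pi_V$ up to a unit of $\CC[S]$. The maps $\phi_V$ are isomorphisms for all $V$, $\sigma$ and $x$.
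\end{theorem}

{\em Proof.} The map $y\mapsto\sigma q^{2y}$ identifies the completed local ring of $\s^*$ at $x$ with that of $\tau S$ at $g$. In this ring, $\phi(\delta_V)=\delta_V$ by Corollary \ref{cor:center}. By Lemma \ref{lem:adm}, 1), $\Pi_V$ and $p_V$ differ there by a unit. So Lemma \ref{lem:PRV} and (\ref{eq:det}) show that $\Pi_V$ divides $\delta_V$ in this ring.

Every point of $\tau S$ is of the form $\sigma q^{2x}$. Hence $\Pi_V$ divides $\delta_V$ in $\CC[S]$, and the quotient is a unit by Lemma \ref{lem:width}. Returning to (\ref{eq:det}), we find that $\det\phi_V\cdot\det\phi_V'\cdot(\delta_V^\l/p_V)$ is a unit. So $\det\phi_V$ is a unit.\hfill\qed

\begin{example}
Let $\g=\mathfrak{sl}_3$, $\tau\ne1$ and $V=\CC^3$. The weights of $S$ in $V$ are $0$ and $\pm\al$, with $\al^2=\frac12$. The set $\Sigma$ consists of the pairs $(\pm\al,1)$, $(\pm\al,-1)$ and $(\pm2\al,-1)$. We find that $\delta_V$ is proportional to $z_\rho-q-q^{-1}$. Its zero is the central character of the trivial module over $\g^\tau=\mathfrak{so}_3$.
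\end{example}

{\em Proof of Theorem \ref{thm:main}.} Set $\cZ_n=\cZ/\n_g^n\cZ$. By Corollary \ref{cor:center}, the action of $\cZ$ on $U_n$ factors through $\cZ_n$. So we have a module functor $V\otimes\cZ_n\mapsto V\otimes U_n$, which takes the universal solution of the reflection equation to $e$. By Theorem \ref{thm:det}, it is bijective on $\Hom(V\otimes\cZ_n,\cZ_n)$. By duality in $\cC$, it is fully faithful.

The objects $V\otimes\cZ_n$ are projective among the modules killed by $\n_g^n$, and every such finitely presented module is a cokernel of a map between them. The same holds for the objects $V\otimes U_n$, since every irreducible representation of $L$ is a summand of a representation of $G$. So the functor extends to an equivalence. These equivalences are compatible as $n$ varies. The last statement of the theorem follows from Lemma \ref{lem:adm} and Section \ref{sect:classes}.\hfill\qed\medskip

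{\em Proof of Theorem \ref{thm:KD}.} The algebra $\cZ_1$ acts on $X$. So Theorem \ref{thm:main} gives a module functor $\cF:\langle U_1\rangle\to\langle X\rangle$ with $\cF(U_1)=X$. It preserves $e_{V,U_1}$, hence all the $\tau$-braidings by (\ref{eq:B1}).

Let $\bar I\subset U_1$ be the sum of the images of all morphisms $V\otimes U_1\to U_1$ killed by $\cF$, and let $I$ be its preimage in $U$. Any morphism $V\otimes U_1\to\bar I$ factors through a finite sum of those morphisms, by projectivity, and so it is killed by $\cF$. By duality, $\cF$ kills a morphism $V\otimes U_1\to V'\otimes U_1$ if and only if its image lies in $V'\otimes\bar I$. Therefore $\cF$ induces a faithful functor on $\langle U/I\rangle$. In particular,
\begin{equation}\label{eq:rank}
\on{Im}\big(\cZ(V)\to\Hom(V\otimes X,X)\big)\simeq\Hom_L(V,U/I).
\end{equation}

Assume now that $I$ is the kernel of a character $\zeta$, and that $\End(X)=\CC$. We may take $x=\rho_\l+\zeta$. The simple objects of $\langle U/I\rangle$ are the $E_\mu\otimes\CC_\zeta$, where $E_\mu$ is the irreducible $L$-module of highest weight $\mu$. Let $X_\mu$ be their images. By Corollary \ref{cor:center}, $X_\mu$ has central character $\sigma q^{2(x+\mu)}$. By Lemma \ref{lem:adm}, 3), this differs from that of $X$ unless $\mu=0$. The action of $\cZ(\one)$ is natural, so $\Hom(X_\mu,X)=0$ for $\mu\ne0$. Hence $\dim\Hom(V\otimes X,X)=\dim V^L$, and the functor is full by duality. It is then an equivalence, since idempotents split.\hfill\qed

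\section{Applications}

In this section, we apply the equivalence to dynamical twists, to homogeneous spaces, and to coideal subalgebras.

\subsection{Dynamical twists}

Let $\sigma\in\tau S$ have finite order and let $x$ be generic. On the Verma modules over $\l$ with highest weights in $x-\rho_\l+\Lambda$, the associator $\Psi$ is a dynamical pseudotwist $\Psi_\s(y)$, $y\in x+\Lambda$, with base $\s$. Up to conventions, it is the composite pseudotwist of \cite[Proposition 4.10]{EE}. For $\sigma=1$, it is that of \cite[Theorem 3.2]{EE} with the Cartan subalgebra as base.

On the quantum side, let $h$ now denote the $S$-weight operator, let $c=(12)\circ R$, and set $b(y)=\sigma q^{2(y,h)+h^2}$. Consider dynamical twists for $U_q(\g)$, i.e., invertible $S$-invariant counital solutions of
$$
J^{12,3}(y)J^{1,2}(y+h^{(3)})=J^{1,23}(y)J^{2,3}(y),\qquad y\in x+\Lambda.
$$
Assume that $J$ commutes with $\sigma\otimes\sigma$ and satisfies
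\begin{equation}\label{eq:ABRR}
R\,J(y)\,b^{(2)}(y)=q^{(h^{(1)},h^{(2)})}\,b^{(2)}(y)\,J(y).
\end{equation}
Up to conventions, this is the equation of \cite{ABRR} when $\tau=1$, and its twisted form from \cite{ESS} in general. Its triangular solutions are the twists of \cite{EV} and \cite{ESS}.

\begin{corollary}\label{cor:twists}
Any such $J$ is gauge equivalent to $\Psi_\s$ through the Kazhdan--Lusztig equivalence. That is, the module categories which they define are equivalent by a functor fixing each simple object $X_y$.
\end{corollary}

{\em Proof.} We check that $b$ is a $\tau$-braiding on the category defined by $J$. Identity (\ref{eq:B2}) says that $J$ commutes with $\Delta(b)=q^{2(h^{(1)},h^{(2)})}b^{(1)}b^{(2)}$, which holds by assumption. Using (\ref{eq:ABRR}) and its flip, we get
$$
J^{-1}R^{2,1}J^{2,1}b^{(1)}(J^{2,1})^{-1}RJ=J^{-1}\Delta(b)J\,(b^{(2)})^{-1}=q^{2(h^{(1)},h^{(2)})}b^{(1)},
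$$
which is (\ref{eq:B1}).

So both categories are of Verma type $(\sigma,x)$. By Proposition \ref{prop:center}, in both of them $X_x$ has central character $g=\sigma q^{2x}$. Since $x$ is generic, $\delta_V(g)\ne0$ by Theorem \ref{thm:det}. Hence the map $\cZ(V)/\n_g\cZ(V)\to\Hom(V\otimes X_x,X_x)$ is injective. Both spaces have dimension $\dim V[0]$, so both categories are equivalent to $\langle\cZ/\n_g\cZ\rangle$. The objects $X_y$ correspond to each other, because their central characters are pairwise distinct by Lemma \ref{lem:adm}, 3).\hfill\qed

\subsection{Homogeneous spaces}

Let $\sigma\in\tau S$ have finite order. The internal endomorphism algebra of the trivial object of $\Rep L$ is $\CC[G/L]$, with the product twisted by the value of $\Psi$ on the trivial $\l$-module. Call it $\CC_q[G/L]$. Up to exchanging left and right, it is the quantization of the De Concini space $G/L$ given in \cite[Section 6.3]{EE}.

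Set $g=\sigma q^{2\rho_\l}$. Let $\mathcal R\subset\cZ$ be the radical of the trace form at $g$: a morphism $a\in\cZ(V)$ lands in $\mathcal R$ if and only if $(a,b)\in\n_g$ for all $b\in\cZ(V^*)$.

\begin{corollary}\label{cor:classes}
$\mathcal R$ is the largest proper invariant ideal of $\cZ$ containing $\n_g$, and $\cZ/\mathcal R\simeq\CC_q[G/L]$. In particular, $\dim\Hom(V,\cZ/\mathcal R)=\dim V^L$ for all $V$, and the finitely generated projective equivariant $\cZ/\mathcal R$-modules form a category equivalent to $\Rep L$.
\end{corollary}

{\em Proof.} The point $\rho_\l$ is rational, hence admissible. By Theorem \ref{thm:main}, the maps $\cZ(V)\to\Hom_L(V,\CC)$ are onto, so $\cZ\to\CC_q[G/L]$ is onto. Its kernel is $\mathcal R$, since the composition pairing of the semisimple category $\Rep L$ is nondegenerate. A proper invariant ideal containing $\n_g$ meets $\cZ(\one)$ in $\n_g$, so it lies in $\mathcal R$.\hfill\qed

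\subsection{Quantum symmetric pairs}

We state the properties of coideal subalgebras that we need, which makes the result independent of conventions. Let $\sigma\in G\tau$ have finite order, and let $L=G^\sigma$. Let $\Omega\subset\CC$ be a connected open set containing $0$, and let $\Omega'\subset\Omega\setminus\QQ$ have countable complement in $\Omega$.

Suppose that for each $\kappa\in\Omega'$ we are given a left coideal subalgebra $B\subset U_q(\g)$ and a $\tau$-braiding on the category of finite dimensional $B$-modules. Let $\CC$ be the trivial $B$-module, and set $K_V=e_{V,\CC}$. Writing operators in canonical bases, we assume:

\smallskip
(i) each $K_V$ is given by a meromorphic function on $\Omega$, regular at $0$ with value $\sigma$;

(ii) there are elements of the augmentation ideal of $B$ whose matrices tend, as $\kappa\to0$, to those of a set of generators of $\l$.
\smallskip

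The main example is given by the coideal subalgebras of Letzter \cite{Le}, with parameters having the standard classical limit. There $\on{Ad}\sigma$ is an involution, and $K$ is the universal $K$-matrix of \cite{BK,Kol}; see \cite{DNTY2} for its classical limit. The set $\Omega'$ may include every value to which these constructions specialize, such as those with $0<q<1$ \cite{DNTY1}.

\begin{theorem}\label{thm:QSP}
For each $\kappa\in\Omega'$, there is a character $\zeta$ of $\l$ such that the trivial $B$-module has central character $\sigma q^{2(\rho_\l+\zeta)}$. Assume that $\zeta$ is admissible; this is automatic if $\l$ is semisimple. Then:

1) The $\tau$-braided module category generated by the trivial $B$-module is equivalent to the KZ category of the modules $E\otimes\CC_\zeta$, $E\in\Rep L$.

2) Every object of $\cC$ is a semisimple $B$-module. Its simple summands have the same dimensions and multiplicities as those of its classical limit over $L$.

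3) If $V\simeq\tw V$, the representation of the braid group of type $B_n$ on $V^{\otimes n}$ defined by $R$ and $K$ is equivalent to the monodromy representation of the twisted KZ equation on $V^{\otimes n}\otimes\CC_\zeta$.
\end{theorem}

{\em Proof.} Conjugating, we may take $\sigma\in\tau S$ on the KZ side. By (ii) and semicontinuity, $\dim\Hom_B(V,\CC)\le\dim V^L$ for small $\kappa$. In the bases of the proof of Proposition \ref{prop:free}, the map $\cZ(V)\to V^*$ defined by $K$ has meromorphic entries. Its minors of size larger than $\dim V^L$ thus vanish identically. So its rank is at most $\dim V^L$ for every $\kappa\in\Omega'$.

Whenever the central character is written as $\sigma q^{2x}$ with $x$ admissible, (\ref{eq:rank}) gives $\dim\Hom_L(V,U/I)\le\dim V^L$ for all $V$. As $U/I$ contains the constants, this forces $U/I=\CC$. So $x$ is conjugate to $\rho_\l+\zeta$ for a character $\zeta$.

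By (i), near $\kappa=0$ the central character has the form $\sigma\exp(2\pi i\,y)$, where $y$ is holomorphic in a root of $\kappa$ and vanishes at $0$. For rational $\nu$ and $a$, the function $(y,\nu)+a\kappa$ takes the value $1$ only on a countable set. So $x=y/\kappa$ is admissible for all but countably many small $\kappa$. For these $\kappa$, the central character lies in the image of $\sigma q^{2\rho_\l}Z(L)^0$, where $Z(L)^0$ is the connected center of $L$. This is an analytic condition on $\kappa$, because $\CC[\tau S]$ is finite over $\CC[G\tau]^G$. Hence it holds on all of $\Omega'$, which gives $\zeta$. Now 1) follows from the preceding paragraph and Theorem \ref{thm:KD}.

Let $X_\mu$ be the $B$-module corresponding to $E_\mu\otimes\CC_\zeta$, and let $0\ne Y\subset X_\mu\subset V$ be a submodule. By duality there is a nonzero map $V^*\otimes Y\to\CC$. So the summand of $V^*\otimes Y$ with the generalized central character of $\CC$ is nonzero. It lies in the corresponding summand of $V^*\otimes X_\mu$, which is a sum of trivial modules. We obtain a nonzero map $\CC\to V^*\otimes Y$, hence a nonzero map $V\to Y$. By 1), a nonzero map $V\to X_\mu$ is onto. So $Y=X_\mu$, and $X_\mu$ is simple.

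Next, extend $\mu+\rho_\l\mapsto\dim X_\mu$ to a $W_\l$-antiinvariant function $f$ on $\rho_\l+\Lambda$. The fusion rules of $L$ give
$$
\sum_\nu\dim V[\nu]\,f(y+\nu)=\dim V\cdot f(y)\qquad(V\in\cC).
$$
The only point of $S$ at which all the characters of $G$ take their value at $1$ is $1$ itself. So $f$ is a polynomial. Taking $V=\g$, we see that its top homogeneous part is harmonic.

This top part has the form $\varpi f_0$, where $\varpi$ is the product of the positive coroots of $L$ and $f_0$ is $W_\l$-invariant. We have $f_0\ge0$, since dimensions are positive. The polynomial $\varpi$ is harmonic too, and harmonic polynomials of different degrees are orthogonal on the sphere. Hence $f_0$ is constant and $f$ is proportional to $\varpi$. As $\dim X_0=1$, Weyl's formula gives $\dim X_\mu=\dim E_\mu$. This proves 2).

Finally, $V^{\otimes n}=\bigoplus_\mu\Hom_B(X_\mu,V^{\otimes n})\otimes X_\mu$. By 1), the braid group acts on each multiplicity space as it does on the KZ side. Together with 2), this gives 3).\hfill\qed

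\end{document}
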